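# Invertible motivic spectra from buildings and quadrics, and Hu's conjecture over real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach an invertible motivic spectrum to every reductive group scheme over an arbitrary base. We prove that smooth affine quadrics are invertible over every base, including in characteristic 2, with no prime inverted. We also prove Hu's relation between affine Pfister quadrics in SH(k) for every field of characteristic not 2, including formally real fields.

## 1. Introduction

All schemes are quasi-compact and quasi-separated. Let SH(S) be the stable motivic homotopy category, with unit **1** and Tate sphere T. For a smooth S-scheme X, or a simplicial one, put

$$[X]=\Sigma^\infty_+X,\qquad e(X)=\operatorname{cofib}([X]\to\mathbf 1).$$

Thus e(X) is the suspension of the reduced spectrum of X. We have e(∅) = **1**, and e(X∗Y) = e(X)⊗e(Y) for joins. For a nondegenerate quadratic form q with 2 invertible, put $X_q=\{q=1\}$ and $e(q)=e(X_q)$.

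### Previously known results

- Hu [Hu] proved that affine Pfister quadrics of small dimension are invertible in SH(k). She conjectured the relation in Theorem C below and proved it in low dimensions.
- Bachmann [B1] proved that the motive of e(q) is invertible over perfect fields of characteristic not 2, with the exponential characteristic inverted. He also proved Hu's relation for motives.
- In [B2] he lifted invertibility to SH(k) in characteristic 0, and for perfect fields of odd characteristic after inverting the characteristic. He lifted Hu's relation for perfect fields of finite 2-étale cohomological dimension. This excludes all formally real fields, such as ℚ.
- Vishik [Vi] worked in DM(k,𝔽₂). He found the inverse of e(q), introduced invertible motives det(Q) for projective quadrics Q, and determined all relations among them.
- De Clercq and Tanania [DT] extended Bachmann's conservativity and Pic-injectivity theorem, with 𝔽_p-coefficients, to a category containing the flag varieties of groups of inner type.

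### New results

Let G be a reductive S-group scheme. Let $\mathcal P_G$ be the scheme of its fibrewise proper parabolic subgroups, ordered by inclusion. The nerve $N\mathcal P_G$ is a simplicial smooth projective S-scheme, a motivic version of the Tits building. Define the *Steinberg spectrum*

$$\mathrm{St}_G=e(N\mathcal P_G)\in \mathrm{SH}(S).$$

**Theorem A.** *For every scheme S and every reductive S-group scheme G, the spectrum $\mathrm{St}_G$ is invertible.*

Call a quadratic form on a vector bundle *nonsingular* if no geometric fibre has a nonzero isotropic vector in the radical of the polar form. An *affine quadric of dimension d* is a scheme

$$X=\{v\in V:\lambda(v)=1,\ q(v)=0\},$$

where V has rank d+2, the map λ: V→𝒪 is a linear surjection, and q and $q|_{\ker\lambda}$ are nonsingular. So X is the complement of a smooth hyperplane section in a smooth projective quadric. Every $X_q$ is of this form.

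**Theorem B.** *For every scheme S and every affine quadric X over S, the spectrum e(X) is invertible. If 2 is invertible on S and (V,q) is nondegenerate, then*

$$e(\langle1\rangle\perp q)\otimes e(-q)\simeq\Sigma\,\mathrm{Th}(V).\tag{1}$$

**Theorem C** (Hu's conjecture, in the form stated in [B1, §6]). *Let k be any field of characteristic not 2. Let π be an n-fold Pfister form over k and let b∈k^×. Then in SH(k)*

$$e(\pi\perp-b\pi)\otimes e(b\pi)\simeq T^{2^n}\otimes e(\pi).$$

For G over a field K, let $r_K(G)$ be its semisimple K-rank. Let $d_K(G)$ be the dimension of the unipotent radical of a minimal K-parabolic subgroup. A field is *p-special* if all its finite extensions have p-power degree.

**Theorem D.** *Let k have characteristic 0, and assume that p=2 or that k is p-special. Let $G_1,\dots,G_s$ be reductive k-groups and let $n_i\in\mathbb Z$. The motive of $\bigotimes \mathrm{St}_{G_i}^{\otimes n_i}$ is isomorphic to $\mathbf 1(a)[2a+b]$ in DM(k,𝔽_p) if and only if, for every p-special field K⊃k,*

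$$\sum n_i\,d_K(G_i)=a\quad\text{and}\quad\sum n_i\,r_K(G_i)=b.$$

For G=SO(q) with dim q≥3, the numbers $d_K,r_K$ are those which characterize det(Q) in [Vi, §3]. Theorems A and D thus extend Vishik's determinants to all reductive groups. The extension gives new classes.

**Corollary E.** *Let k have characteristic 0 and let p be an odd prime. Let $A_1,\dots,A_s$ be central division algebras of degree p generating distinct subgroups of Br(k). The classes $\mathrm{St}_{\mathrm{SL}_1(A_i)}$ are linearly independent in Pic(SH(k)) modulo the subgroup generated by spheres and affine quadrics.*

To my knowledge, Theorems A and D and Corollary E are new. Theorem B is new over general bases and in characteristic 2. Theorem C is new for formally real fields beyond Hu's low-dimensional cases.

## 2. Isotropy separation

We use the six functors, purity, continuity, the smooth blow-up formula, and dualizability of Thom spaces over smooth proper schemes [CD, Ho]. We also use two further facts.

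- Over a noetherian scheme of finite dimension, pullback to the residue fields is jointly conservative [BH, Prop. B.3].
- Over a field k of characteristic not 2, we have End(**1**)=GW(k), and [**1**,ΣE]=0 for connective E [M]. Colimits of objects [X] are connective.

The method of this section is modelled on Bachmann's fixed point functors and their Čech reformulation in [Vi].

For X smooth of finite type over S, let Č(X) be the Čech nerve and put $C_X=e(\check C(X))$. This is an idempotent algebra. We say that a statement holds *modulo X* if it holds in $C_X$-modules after tensoring with $C_X$.

**(a)** Let Z be smooth over S, and suppose X has a point over every residue field of Z. Then [Z], and every Thom space over Z, vanishes modulo X. Indeed, X×Z→Z has sections Nisnevich locally, so $C_X|_Z=0$.

**(b)** If $F|_X=0$ and F vanishes modulo X, then F=0. Indeed, the projection formula gives F⊗[Č(X)]=0.

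For a field point Spec K→S, let $X^K$ be the union of the connected components of $X_K$ with no K-point. Let ν(K) be the number of geometric components of $X^K$. A connected smooth variety with a rational point is geometrically connected. Hence ν(K′)<ν(K) whenever $X^K(K')\ne\emptyset$.

**Lemma 1.** *A dualizable E∈SH(S) is invertible in each of the following cases.*

1. *$E|_X$ is invertible, and E is invertible modulo X.*
2. *S is noetherian of finite dimension, and $E_K$ is invertible modulo $X^K$ for every field point K.*

*Proof.* Let F be the cofibre of the evaluation E^∨⊗E→**1**. Its formation commutes with exact monoidal functors. In case 1, apply (b).

In case 2 we show $F_K=0$ by induction on ν(K). By induction, $F_K$ vanishes at every point of $X^K$, hence on $X^K$. It also vanishes modulo $X^K$, so $F_K=0$ by (b). Therefore F=0. ∎

## 3. Steinberg spectra

The scheme $\mathcal P_G$ is smooth and projective over S. The scheme of chains P₀⊂…⊂P_m is finite étale over it [SGA3, XXVI.3]. Strict chains form an open and closed subscheme, which is empty for large m. The skeletal filtration therefore shows that $\mathrm{St}_G$ is dualizable. Its formation commutes with base change.

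For a proper scheme f: Z→Spec k put $h(Z)=f_*\mathbf 1$. For a simplicial proper scheme put $h(Z_\bullet)=\lim h(Z_m)$. For a closed pair put h(Z,Z′)=fib(h(Z)→h(Z′)). In the smooth case, h(Z)=[Z]^∨.

The next lemma is a form of descent for hyperenvelopes, in the spirit of Gillet and Soulé.

**Lemma 2.** *The functor h sends the following maps to equivalences.*

1. *Maps of simplicial proper k-schemes that are weak equivalences on K-points for all fields K⊃k.*
2. *Maps of closed pairs (Z,Z′)→(Y,Y′) of such objects that induce degreewise bijections Z(K)∖Z′(K)→Y(K)∖Y′(K) for all K.*

*Proof.* For E∈SH(k), the functor $Z\mapsto\operatorname{map}_{\mathrm{SH}(Z)}(E_Z,\mathbf 1)$ is a cdh sheaf on k-schemes of finite type [C, Prop. 3.7]. This cdh topos is hypercomplete [Vo]. Henselian valuation rings R give a conservative family of points for it [GK]. For proper Z we have Z(R)=Z(Frac R). So a map as in 1 is a cdh-local equivalence, which proves 1.

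In case 2 the square of K-points is a pushout along a monomorphism. Apply 1 to the map from the double mapping cylinder of Y′←Z′→Z to Y. ∎

We now prove a motivic Solomon–Tits theorem. As in the classical theorem, the idea is to remove the simplices opposite to a given one.

**Proposition 3.** *Let G be reductive over a field k. Let P be a proper parabolic subgroup with Levi subgroup L and unipotent radical U of dimension d. Let P⁻ be the opposite parabolic with P∩P⁻=L. Let 𝒜 be the finite étale poset of parabolics Q with P⁻⊊Q⊊G. Then*

$$\mathrm{St}_G\simeq\Sigma T^d\otimes \mathrm{St}_L\otimes e(N\mathcal A).$$

*Proof.* Write 𝒫 for $\mathcal P_G$. Let O⊂𝒫 be the open subscheme of parabolics opposite to P. Conjugating P⁻ gives O≅U≅𝔸^d. Put 𝒫′=𝒫∖O. Below we replace all schemes by their reductions, which changes neither h nor field points.

*Step 1: N𝒫′(K) is contractible for every field K⊃k.*

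The complex N𝒫(K) is the barycentric subdivision of the spherical building of $G_K$ [BT]. Choose an interior point x of the simplex of P. Each opposite simplex contains exactly one antipode of x, and these are all the antipodes. Use them as subdivision points.

Then N𝒫′(K) is a deformation retract of the complement of the antipodes. This complement is the open ball of radius π about x in a CAT(1) space [AB, Ch. 12]. It contracts along the unique geodesics to x.

Lemma 2 now gives h(N𝒫′)≃**1**. Hence

$$\mathrm{St}_G^\vee\simeq\Sigma^{-1}h(N\mathcal P,N\mathcal P').\tag{2}$$

*Step 2: excision.*

Let ℰ⊂𝒫 be the closed subposet of parabolics comparable with P⁻, and put ℰ′=ℰ∖{P⁻}. The parabolics strictly contained in P⁻ form a copy of $\mathcal P_L$. So Nℰ′ is the join $N\mathcal P_L*N\mathcal A$, and Nℰ is the cone on it.

Let Ō be the closure of O in 𝒫, and put ∂=Ō∖O. Let 𝒢⊂Ō×ℰ×𝒫 be the closure of

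$$\{({}^uP^-,\,Q,\,{}^uQ):u\in U,\ Q\in\mathcal E\}.$$

Order 𝒢 by equality in the first coordinate and inclusion in the other two. Over O it equals U×ℰ. Let 𝒢′ be the preimage of 𝒫′ under the third projection.

At every point (R,Q,Q′) of 𝒢, the parabolics Q and Q′ have the same type, R is comparable with Q′, and R has the type of P⁻. This holds because these are closed conditions. So Q′∈O forces Q=P⁻ and R=Q′∈O. We obtain maps of closed pairs

$$(N\mathcal P,N\mathcal P')\leftarrow(N\mathcal G,N\mathcal G')\to\bigl(\bar O\times N\mathcal E,\ \bar O\times N\mathcal E'\cup\partial\times N\mathcal E\bigr).$$

In each pair, the K-points of the complement are identified with

$$U(K)\times\{\text{chains in }\mathcal E(K)\text{ containing }P^-\}.$$

For the first pair, this uses that distinct elements of O(K) are incomparable. By Lemma 2, the three pairs have the same value of h.

Now h(Ō,∂) is the compactly supported cohomology of 𝔸^d, namely T^{−d}. By the Künneth formula, the third pair gives $T^{-d}\otimes(\mathrm{St}_L\otimes e(N\mathcal A))^\vee$. Substitute this in (2) and dualize. ∎

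**Corollary 4.** *Let G be reductive over a field K. Modulo $(\mathcal P_G)^K$ we have $\mathrm{St}_G\simeq\Sigma^{r_K(G)}T^{d_K(G)}$.*

*Proof.* Put $r=r_K(G)$. If r=0, then $\mathcal P_G$ has no K-point, and (a) gives the claim.

Otherwise apply Proposition 3 with P minimal. Minimal K-parabolics are conjugate, and dimension is locally constant on $\mathcal P_G$. So the parabolics strictly contained in P⁻ lie in components without K-points. By (a), $\mathrm{St}_L$ becomes **1**.

A parabolic containing P⁻ is determined by its type. Hence a nonrational point of 𝒜 has a type that is not Galois invariant, and it too lies in a component without K-points. By (a), we may replace 𝒜 by the constant poset 𝒜(K). This is the poset of nonempty proper subsets of an r-element set. So e(N𝒜) becomes $\Sigma^{r-1}\mathbf 1$. ∎

*Proof of Theorem A.* By noetherian approximation, G is pulled back from a scheme of finite type over ℤ. Over that scheme, apply Corollary 4 and Lemma 1(2) with $X=\mathcal P_G$. ∎

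## 4. Affine quadrics

Let X be an affine quadric of dimension d≥0 with a section x. Put V₀=ker λ and $q_0=q|_{V_0}$. For v∈V₀ we have

$$q(tx+v)=t\,\ell(v)+q_0(v),$$

where ℓ: V₀→𝒪 is surjective because q is nonsingular. Put V₁=ker ℓ.

The form $q_0|_{V_1}$ is nonsingular. Indeed, suppose w is a nonzero isotropic vector in its radical on a geometric fibre. The polar form of q₀ pairs w with V₀ by −tℓ for some scalar t. Then tx+w is a nonzero isotropic vector in the radical for q, a contradiction.

Therefore

$$X'=\{w\in V_0:\ell(w)=1,\ q_0(w)=0\}$$

is an affine quadric of dimension d−1. In dimension −1 an affine quadric is empty.

**Proposition 5.** $(\Sigma^{-1}e(X))^\vee\simeq \mathrm{Th}(-V_1)\otimes e(X')$.

*Proof.* Let ℙ be the bundle of lines in V₀. Let H⊂ℙ be given by ℓ=0 and Q₀⊂ℙ by q₀=0. They meet transversally in the smooth quadric Q₁.

With x as origin, X is given by q₀(v)+ℓ(v)=0 in V₀. Its blow-up at x is

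$$\tilde X=\{([w],sw):s\,q_0(w)+\ell(w)=0\}\subset\mathcal O_{\mathbb P}(-1),$$

with exceptional divisor H. The projection $\tilde X\to\mathbb P$ is an isomorphism over ℙ∖Q₀. The rest of $\tilde X$ is the line bundle $\mathcal O(-1)|_{Q_1}$, which meets H transversally in its zero section.

By purity and homotopy invariance, $[H]/[H\setminus Q_1]\to[\tilde X]/[\mathbb P\setminus Q_0]$ is an equivalence. Together with the blow-up formula, this gives

$$\Sigma^{-1}e(X)\simeq[X]/[x]\simeq[\tilde X]/[H]\simeq[\mathbb P\setminus Q_0]/[H\setminus Q_1].$$

Let j: ℙ∖Q₀→ℙ, j′: H∖Q₁→H and i: H→ℙ be the inclusions. The dual of the last quotient is the pushforward to S of $\operatorname{fib}(j_*\mathbf 1\to i_*j'_*\mathbf 1)$. Transversality and purity give $i^*j_*\mathbf 1\simeq j'_*\mathbf 1$. So this fibre is the extension by zero of $(j_*\mathbf 1)|_A$, where A=ℙ∖H.

The scheme a: A→S is a V₁-torsor, and A∩Q₀=X′. Write c: X′→A for the inclusion. By localization, the dual we are computing is

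$$\operatorname{cofib}(a_!c_!c^!\mathbf 1\to a_!\mathbf 1).$$

Since $\mathbf 1_A=a^!\mathrm{Th}(-V_1)$, this equals Th(−V₁)⊗cofib([X′]→[A]). Finally [A]≃**1**. ∎

*Proof of Theorem B.* We induct on d, for all bases at once. For d=−1 we have e(X)=**1**.

Let d≥0. The Gysin triangle for the hyperplane section at infinity shows that e(X) is dualizable. After pullback to X, the diagonal is a section. So $e(X)|_X$ is invertible by Proposition 5 and induction. Modulo X we have e(X)≃**1**. By Lemma 1(1), e(X) is invertible.

For (1), take X={t²+q(y)=1} and x=(1,0). Then V₁=V and $X'=\{q(y)=-1/4\}\cong X_{-q}$. Apply Proposition 5. ∎

## 5. Hu's conjecture

We first show that the obstruction to Theorem C lies in the Picard group of the ring GW(k). We then show that it vanishes.

We may assume that k is finitely generated. Write π=⟨1⟩⊥π′, ρ=π⊥−bπ and N=2ⁿ. Put

$$X=X_{-\pi'},\qquad Y=X_{b\pi},\qquad Z=X_{-\pi'\perp b\pi},$$

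$$\Lambda=e(Z)\otimes e(X)^{-1}\otimes e(Y)^{-1}.$$

By (1), we have $e(\rho)\otimes e(Z)\simeq\Sigma T^{2N-1}$ and $e(\pi)\otimes e(X)\simeq\Sigma T^{N-1}$. Hence

$$\Lambda^{-1}\simeq T^{-N}\otimes e(\rho)\otimes e(b\pi)\otimes e(\pi)^{-1}.\tag{3}$$

We must prove Λ≃**1**. This is clear for n=0, where X=∅ and Z=Y.

If q is a sum of m hyperbolic planes, then $X_q$ is an affine-space bundle over 𝔸^m∖0, so e(q)≃T^m. By (3), Λ is trivial over any base on which π is a sum of hyperbolic planes.

We use two standard facts [L]. An isotropic Pfister form is hyperbolic. The nonzero values of a Pfister form are similarity factors. So we may assume that n≥1 and that π is anisotropic. Note that X(K)≠∅ exactly when $\pi_K$ is isotropic.

### 5.1. Reduction to a module over GW(k)

**Lemma 6.** *The inclusion Y→Z is an equivalence modulo X. Hence Λ≃**1** modulo X.*

*Proof.* Let $F=\operatorname{cofib}([Y]\to[Z])\otimes C_X$.

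A K-point of Z satisfies bπ(y)=1+π′(x). Thus either $\pi_K$ is hyperbolic, or b is a quotient of nonzero values of $\pi_K$. In both cases Y(K)≠∅. By (a), F vanishes modulo Y. By (b), it suffices to show $F_K=0$ whenever Y(K)≠∅.

Over such a field bπ≅π. So we may write

$$Z=\{t^2+\pi'(v)-\pi'(x)=1\},\qquad Y=Z\cap\{x=0\}.$$

Let A={t=1, v=x}⊂Z, an affine space. In the coordinates v−x and v+x, the variety Z is the standard split quadric of even dimension. The complement Z∖A is 𝔸¹-contractible by [ADF, §3.1].

The subvariety Y meets A transversally in the single point y₀ given by t=1, v=0. By purity, [Y]/[Y∖y₀]→[Z]/[Z∖A] is an equivalence. Consequently cofib([Y]→[Z])≃e(Y∖y₀).

The form π is isotropic at every point of the smooth closed subscheme {t=1} of Y∖y₀. Its open complement is isomorphic to $\mathbb A^{N-1}\setminus X$ by (t,v)↦v/(1−t). By purity and (a), modulo X we get

$$[Y\setminus y_0]\simeq[\mathbb A^{N-1}\setminus X]\simeq[\mathbb A^{N-1}]\simeq\mathbf 1,$$

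compatibly with the maps to **1**. So $F_K=0$. ∎

Since k is finitely generated, the orderings induced by embeddings k→ℝ are dense among all orderings, by the Artin–Lang theorem. Signatures are locally constant functions of the ordering.

**Lemma 7.** *The object Λ is a retract of a finite sum of copies of **1**.*

*Proof.* Let 𝔱⊂GW(k) be the ideal generated by the products of a map **1**→Λ and a map **1**→Λ⁻¹. It suffices to show 𝔱=GW(k).

Every maximal ideal of GW(k) is the kernel of the rank modulo a prime, or of a signature modulo an odd prime [L, Ch. VIII]. We show that none of them contains 𝔱.

*Rank modulo 2, and orderings where π is definite.* On X^m with m≥1, the form π is Nisnevich locally hyperbolic, so Λ is locally trivial. By descent, $\Lambda^{\pm1}\otimes[X^m]$ is connective. Hence so is $\Lambda^{\pm1}\otimes[\check C(X)]$. Therefore

$$[\mathbf 1,\Lambda^{\pm1}]\to[\mathbf 1,\Lambda^{\pm1}\otimes C_X]$$

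is surjective. Lift the trivialization of Lemma 6 and its inverse to α: **1**→Λ and α′: **1**→Λ⁻¹. Put w=αα′∈𝔱.

Then w−1 factors through [Č(X)]. By connectivity it factors through [X]. Pass to motives with 𝔽₂-coefficients over the perfect closure of k. This shows that rank(w−1) is congruent modulo 2 to the degree of a zero-cycle on X. By Springer's theorem, rank(w) is odd.

If π is definite for an embedding k→ℝ, then X(ℝ)=∅. Real realization then shows that w has signature 1. By density, w has signature 1 at every ordering where π is definite.

*Rank modulo odd primes.* Write π=⊗⟨1,−a_i⟩. Let c be one of the a_i, and put K=k(√c). Choose an equivalence $g:\mathbf 1\to\Lambda_K$. For γ∈GW(K), the étale transfer gives tr(γg): **1**→Λ. Over a field containing √c, this map becomes the sum of the two conjugates of γg.

Over $\bar k$, the two conjugates g₁, g₂ of g both generate $[\mathbf 1,\Lambda_{\bar k}]\cong\mathbb Z$. Write $\alpha_K=\gamma g$. Then $\alpha_{\bar k}=\operatorname{rank}(\gamma)g_1=\operatorname{rank}(\gamma)g_2$. This is nonzero because rank(w) is odd. So g₁=g₂, and tr(g)·tr(g⁻¹)∈𝔱 has rank 4.

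*Orderings where π is indefinite.* Choose c=a_i positive at the given ordering, and put γ=⟨1⟩+⟨√c⟩. Over the real closure, the conjugates of γ have signatures 2 and 0. The conjugates of g are equivalences. So tr(γg)·tr(γg⁻¹)∈𝔱 has signature ±4. ∎

Retracts of finite sums of **1** form a tensor category equivalent to that of finitely generated projective GW(k)-modules. Thus

$$\Pi=[\mathbf 1,\Lambda]$$

is an invertible GW(k)-module, and Λ≃**1** if and only if Π is free.

If k is not formally real, the rank GW(k)→ℤ has nil kernel. So Π is free, and Theorem C follows. **From now on k is formally real.** For an ordering σ, write $\Pi_\sigma=\Pi\otimes_{\mathrm{GW}(k)}\mathbb Z$, using the signature at σ.

**Lemma 8.** *If some θ∈Π generates $\Pi_\sigma$ for every embedding σ: k→ℝ, then Π is free.*

*Proof.* Evaluate finitely many generators of Π^∨ on θ. The hypothesis says that the signatures of the resulting elements have greatest common divisor 1. By density this holds at all orderings.

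Every maximal ideal of the Witt ring W(k) contains the kernel of a signature. Hence θ generates Π⊗W(k). Finally $\mathrm{GW}(k)=W(k)\times_{\mathbb F_2}\mathbb Z$, and both $\mathbb F_2^\times$ and Pic(ℤ) are trivial. By Milnor patching, Pic(GW(k))→Pic(W(k)) is injective. ∎

### 5.2. The case n≤3

Here π is the norm of a composition algebra D, and π′ is its restriction to 1^⊥. For (x,y)∈X×Y we have π(1+x)=0. So there are two 𝔸¹-paths in Z:

$$t\mapsto\bigl(tx,\ y(1+tx)\bigr),\qquad s\mapsto\bigl(x,\ s\,y(1+x)\bigr).$$

They agree at t=s=1, and together they join (0,y) to (x,0). They define a map X∗Y→Z, hence an element θ∈Π. By Lemma 8, it suffices to check that this map is an equivalence on real points for each embedding k→ℝ.

If π is definite, then X(ℝ)=∅. The map is the inclusion Y(ℝ)→Z(ℝ), which is a homotopy equivalence.

If π is indefinite, Cayley–Dickson doubling gives a ℤ/2-grading $D_{\mathbb R}=D_+\oplus D_-$, with π positive on D₊ and negative on D₋. Let ε be the sign of b. The spaces X(ℝ) and Y(ℝ) retract onto the unit spheres of D₋ and $D_\varepsilon$. Projection gives a homotopy equivalence $Z(\mathbb R)\to(D_-\oplus D_\varepsilon)\setminus0$.

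For x and y in these spheres we have $yx\in D_{-\varepsilon}$. So the two paths project to (tx,y) and (x,sy). This is the standard identification of the join of two spheres with the boundary of a product of discs. It is an equivalence.

### 5.3. The case n≥4

No composition algebra is available, and we use spinors instead.

Let KO be the hermitian K-theory ring spectrum [PW]. It is T⁴-periodic, it represents Grothendieck–Witt theory on smooth schemes, and its unit induces an isomorphism GW(k)→[**1**,KO]. Lemma 7 therefore gives

$$\Pi\cong \mathrm{KO}^0(\Lambda^{-1}),\tag{4}$$

compatibly with field extensions.

A superscript "−" will denote the result of inverting 2 and taking the summand on which ⟨−1⟩ acts as −1. Real realization is an equivalence SH(ℝ)⁻≃SH[1/2], by [B3].

**Lemma 9.** *Let q∈I³(k) have dimension 2m. Suppose that at every embedding k→ℝ its positive and negative indices u, v are divisible by 8. Then there are classes*

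$$\theta_q\in \mathrm{KO}^0(e(q)),\qquad\xi_q\in \mathrm{KO}^0\bigl(\Sigma^{-1}e(\langle1\rangle\perp q)\bigr)$$

*with the following properties for every such embedding.*

1. *Over ℂ, both spectra are T^m, and each class generates KO⁰(T^m)≅ℤ.*
2. *In SH(ℝ)⁻, both spectra are T^u, and each class generates KO⁰(T^u)⁻≅ℤ[1/2].*

*Proof.* The identifications of the spectra follow from (1) and the hyperbolic case over ℂ, and from real realization over ℝ. The groups are then given by periodicity.

*Construction.* Since q∈I³(k), its Clifford algebra is End(Δ) for some vector space Δ. Consider the anti-involution fixing the vectors of q. It is of orthogonal type, because 8 divides 2m. Indeed, the type depends only on the dimension, and for the positive definite real form the vectors act by symmetric matrices. So this involution is adjoint to a symmetric form B on Δ.

Normalize the volume element z so that z²=1. It is self-adjoint and anticommutes with vectors. Its eigenspaces give an orthogonal grading Δ=Δ₀⊥Δ₁. For a vector x we have B(xs,xs′)=q(x)B(s,s′).

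Over $X_q$, multiplication by x is therefore an isometry Δ₀→Δ₁. This trivializes the pullback of [Δ₀]−[Δ₁], and defines

$$\theta_q\in\pi_0\operatorname{fib}\bigl(\mathrm{KO}(k)\to \mathrm{KO}(X_q)\bigr)=\mathrm{KO}^0(e(q)).$$

Over {t²+q(x)=1}, the operator tz+x is a self-adjoint involution. Let $\xi_q$ be the reduced class of its +1-eigenbundle, equipped with the form B.

*Topological input.* We use the theorem of Atiyah, Bott and Shapiro [ABS]. If 8 divides j, the real Clifford algebra of a definite form of dimension j has two irreducible graded modules. They are distinguished by whether the volume element acts as the grading operator or its negative. Their clutching classes are the two generators ±β of $\widetilde{KO}{}^0_{\rm top}(S^j)$. The complexification of β generates $\widetilde{KU}{}^0(S^j)$. Up to a fixed sign, the reduced eigenbundle of tz+x represents the same clutching class.

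*Proof of 1.* Forget the form and pass to complex points. This defines a homomorphism $\mathrm{KO}^0(T^m)\to\widetilde{KU}{}^0(S^{2m})$ between infinite cyclic groups. It sends each of our classes to a generator. So each class is a generator.

*Proof of 2.* A symmetric bundle on a real variety splits over the real points into positive and negative parts. Taking their difference gives a natural map from Grothendieck–Witt theory to topological KO-theory. For either spectrum E we obtain a homomorphism

$$\mathrm{KO}^0(E_{\mathbb R})\to\widetilde{KO}{}^0_{\rm top}(S^u)=\mathbb Z\beta.$$

It turns multiplication by ⟨−1⟩ into −1. After inverting 2 it therefore factors through $\mathrm{KO}^0(E_{\mathbb R})^-\cong\mathbb Z[1/2]$. It suffices to show that our classes map to $\pm2^{v/2}\beta$.

Choose an orthogonal basis $e_1,\dots,e_u,f_1,\dots,f_v$ with $e_i^2=1$ and $f_j^2=-1$. Choose a Euclidean product on $\Delta_{\mathbb R}$ for which these elements act orthogonally. Put $\omega=f_1\cdots f_v$. This is a symmetric involution which commutes with the $e_i$ and anticommutes with the $f_j$. So all vectors are self-adjoint for the form (ωs,s′), and B is a scalar multiple of this form.

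The two definite parts of B are thus the eigenspaces of ω. They are graded modules over the Clifford algebra of the $e_i$. Since $z=\pm e_1\cdots e_u\,\omega$, they are of opposite types. If v>0, each consists of $2^{v/2-1}$ irreducible graded modules. If v=0, there is a single irreducible module. Restricting to the sphere in the positive subspace, the difference is $\pm2^{v/2}\beta$ in both cases. ∎

*End of the proof of Theorem C.* A real Pfister form is definite or hyperbolic. Since n≥4, Lemma 9 applies to ρ, bπ and −π. By (1) and (3),

$$\Lambda^{-1}\simeq T^{-2N}\otimes e(\rho)\otimes e(b\pi)\otimes\Sigma^{-1}e(\langle1\rangle\perp-\pi).$$

By periodicity and (4), the product $\theta_\rho\,\theta_{b\pi}\,\xi_{-\pi}$ defines an element θ∈Π.

Fix σ: k→ℝ. In both settings of Lemma 9, each factor is a unit multiple of a periodicity class, and hence so is the product. Part 2 therefore shows that θ generates $\Pi_\sigma[1/2]$. Part 1 shows that θ generates the base change of Π along the rank. Rank and signature agree modulo 2, so θ also generates $\Pi_\sigma/2$.

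Thus θ generates $\Pi_\sigma$. By Lemma 8, Π is free, and Λ≃**1**. ∎

## 6. Relations among Steinberg motives

We work in DM(−,𝔽_p) and write M for the motive. For groups of inner type, the "if" direction is closely related to the Pic-injectivity theorem of [DT]. We give a direct argument for all types.

*Proof of Theorem D.* Put $X=\coprod\mathcal P_{G_i}$ and

$$E=M\Bigl(\bigotimes \mathrm{St}_{G_i}^{\otimes n_i}\Bigr)(-a)[-2a-b].$$

Let K⊃k be p-special, and let C be the motive of $C_{X^K}$. All closed points of $X^K$ have degree divisible by p. Hence Hom(**1**,C)=𝔽_p, and C≠0. By Corollary 4,

$$E_K\otimes C\simeq C(x)[2x+y],$$

where $x=\sum n_id_K(G_i)-a$ and $y=\sum n_ir_K(G_i)-b$.

*Only if.* For V smooth projective of dimension δ, duality gives

$$\operatorname{Hom}\bigl(\mathbf 1(x)[2x+y],M(V)[j]\bigr)=H^{2(\delta-x)+j-y,\ \delta-x}(V,\mathbb F_p).$$

By the usual vanishing ranges, this is zero if j>y or j>x+y. The object C is built from objects M(V)[j] with j≥0. So Hom(**1**(x)[2x+y],C)=0 unless y≥0 and x+y≥0.

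If E≃**1**, then C≃C(x)[2x+y]. This group is then nonzero for both (x,y) and (−x,−y). Hence x=y=0.

*If.* We prove $E_K\simeq\mathbf 1$ for p-special K by induction on ν(K). By induction, E is trivial over a p-special closure of every residue field of $(X^K)^m$, for m≥1.

By continuity, $(X^K)^m$ has a stratification by smooth varieties V such that E is trivial on a finite étale cover V′→V of degree prime to p. By transfer, $E^{\pm1}\otimes M(V)$ is a retract of M(V′), so it is connective. The Gysin triangles show that $E^{\pm1}\otimes M((X^K)^m)$ is connective.

As in Lemma 7, mutually inverse trivializations modulo $X^K$ now lift to maps $\mathbf 1\to E_K^{\pm1}$. Their product in End(**1**)=𝔽_p is nonzero, because C≠0. So **1** is a retract of $E_K$. Since $\operatorname{End}(E_K)=\mathbb F_p$, we get $E_K\simeq\mathbf 1$. This finishes the case where k is p-special.

If p=2 and k is arbitrary, continuity gives an extension k′/k of odd degree and an isomorphism $g:\mathbf 1\to E_{k'}$. Over $\bar k$, the map tr(g) is the sum of an odd number of copies of the unique isomorphism, so it is nonzero. It is therefore nonzero over k′, where it must equal g. Base change to k′ is conservative by transfer, so tr(g) is an isomorphism. ∎

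*Proof of Corollary E.* Suppose $\bigotimes \mathrm{St}_{\mathrm{SL}_1(A_i)}^{\otimes n_i}$ lies in the subgroup generated by spheres and affine quadrics. Replace k by a p-special closure. The A_i still generate distinct nonzero subgroups of the Brauer group. Since p is odd, all quadrics now split, so the product is a sphere $\Sigma^bT^a$.

The rank $r_K(\mathrm{SL}_1(A_i))$ is p−1 if K splits A_i, and 0 otherwise. Theorem D with K=k gives b=0.

Now let K be a p-special closure of the function field of the Severi–Brauer variety of A_j. By Amitsur's theorem, K splits A_j and no other A_i. Theorem D gives (p−1)n_j=0. ∎
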